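\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Hom}{Hom}

\title{Random walls and the asymptotic torsion in each degree}
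\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Analytic torsion determines only the alternating product of the orders of the homology groups. We separate the degrees for closed arithmetic hyperbolic manifolds of simplest type, in every dimension $2n+1$, with coefficients in a strongly acyclic module $M$. Outside degree $n$, we prove that the homology of principal congruence covers has bounded exponent up to a group of arbitrarily small exponential size. Along cofinal congruence towers, this gives the Bergeron--Venkatesh conjecture in every degree with an error at most $C_n\rk M$, which is one order below the main term in the weight. The errors vanish if and only if the mod $\ell$ Betti numbers below degree $n$ grow sublinearly for every prime $\ell$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Backgrounds}

Let $M$ be a local system of lattices with finite homology on a closed manifold $X$. By the theorems of Cheeger \cite{Ch} and M\"uller \cite{Mu78,Mu93}, the analytic torsion of $M\otimes\C$ computes $\sum_q(-1)^q\log|H_q(X,M)|$. This is the arithmetic motivation for its asymptotic study, in which one varies either the manifold or the coefficients.

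Bergeron and Venkatesh vary the manifold. Let $(X_j)$ be a tower of congruence covers of a closed arithmetic hyperbolic manifold of dimension $2n+1$, whose fundamental groups have trivial intersection, and let $M$ be an arithmetic module. They conjecture \cite[Conjecture 1.3]{BV} that
\begin{equation}\label{conj}
\lim_{j\to\infty}\frac{\log|H_q(X_j,M)_\tors|}{\vol(X_j)}=
\begin{cases}c_M&\text{if }q=n,\\ 0&\text{if }q\neq n.\end{cases}
\end{equation}
The constant $c_M>0$ is, up to sign and normalization, the $L^2$-torsion per unit volume. When $M$ is strongly acyclic, they prove \cite[Theorem 1.4 and (1.4.2)]{BV} the alternating sum of these statements:
\begin{equation}\label{alt}
\lim_{j\to\infty}\sum_q(-1)^{q+n}\frac{\log|H_q(X_j,M)|}{\vol(X_j)}=c_M .
\end{equation}

M\"uller \cite{Mu12} varies the coefficients instead. Bismut--Ma--Zhang \cite{BMZ} found the leading term of the torsion for a general class of flat bundles $\{F_p\}$. M\"uller--Pfaff \cite{MP13} treated all compact locally symmetric spaces, and Q.~Ma \cite{Ma} obtained the full expansion of the torsion forms and the $\Gamma$-torsion forms of $F_p$. Here too the torsion is expected to come from the middle degree \cite{MP14}.

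These formulas do not locate the torsion. For $n=1$ one can do so by hand, since only $H_0$ and its dual have to be bounded \cite{BV,MM}. In higher rank there are vanishing theorems in low degrees, due to Ab\'ert--Gelander--Nikolov \cite{AGN}, Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG} and Slutsky \cite{Sl}. Their proofs use features of higher rank which closed hyperbolic manifolds do not have. For $n\geqslant2$, we know of no published upper bound for $H_q(X_j,M)$, $1\leqslant q\leqslant 2n-1$, beyond the one obtained by counting cells, and that bound is at least of the size of the main term. For $n\geqslant3$, formula \eqref{alt} does not even show that $H_n$ grows.

In this paper we estimate each degree separately, for all closed arithmetic hyperbolic manifolds of simplest type.

\subsection{The homology outside the middle degree}

Let $F$ be a totally real field with ring of integers $\cO$. Let $(V,\langle\cdot,\cdot\rangle)$ be an anisotropic quadratic space over $F$ of dimension $m+1\geqslant4$, of signature $(m,1)$ at one real place and positive definite at the others. We write $V_{\mathbb R}$ for the completion at the indefinite place. Let $\Lambda\subset V$ be an $\cO$-lattice on which the form is integral. Let $\Gamma\subset\SO(\Lambda)$ be a torsion-free congruence subgroup contained in $\SO_0(m,1)$. Then $X=\Gamma\backslash\HH^m$ is closed and oriented. For a nonzero ideal $\n\subset\cO$, put
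\begin{equation}
\Gamma_\n=\ker\big(\Gamma\to\mathrm{Aut}(\Lambda/\n\Lambda)\big),\qquad X_\n=\Gamma_\n\backslash\HH^m,\qquad v_\n=\vol(X_\n).
\end{equation}

An \emph{arithmetic module} is a nonzero $\Gamma$-stable lattice $M$ in a rational representation of $\mathrm{Res}_{F/\Q}\SO(V)$. As a representation of $\SO_0(m,1)$, the space $M_\C=M\otimes\C$ is a sum of irreducible representations $E_\lambda$, with highest weights $\lambda=(\lambda_1,\dots,\lambda_{\lfloor(m+1)/2\rfloor})$. Let $\iota(\lambda)$ be the number of nonzero entries of $\lambda$, and let $\iota(M)$ be the least value of $\iota(\lambda)$ among these summands.

When $m=2n+1$, we call $M$ \emph{strongly acyclic} if $\iota(M)=n+1$. This says that no summand is fixed by the Cartan involution, and it gives the spectral gap required for \eqref{alt} by \cite[Lemma 4.1]{BV}. It is also the nondegeneracy condition of \cite{BMZ,Ma} in this setting.

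Our main theorem is the following.

\begin{theo}\label{A}
Let $M$ be an arithmetic module and let $0\leqslant q\leqslant\iota(M)-2$. For every $\varepsilon>0$ there is an integer $N\geqslant1$ such that, for every nonzero ideal $\n$,
\begin{equation}\label{Aeq}
\log\big|N\cdot H_q(X_\n,M)\big|\leqslant\varepsilon\, v_\n .
\end{equation}
If $m=2n+1$ and $M$ is strongly acyclic, this holds for every $q\neq n$.
\end{theo}

In particular, outside the middle degree, the primes not dividing $N$ contribute at most $\varepsilon v_\n$ in total, uniformly in the level.

\subsection{The growth rate in each degree}

In the rest of the introduction $m=2n+1$. A \emph{tower} is a decreasing sequence of nonzero ideals $\n_j$ whose norms tend to infinity. It is \emph{cofinal} if every nonzero ideal divides some $\n_j$, as for $\n_j=j!\,\cO$. We write $X_j=X_{\n_j}$ and $v_j=v_{\n_j}$.

\begin{theo}\label{B}
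There is a constant $C_n$, depending only on $n$, such that for every cofinal tower, every strongly acyclic $M$ and every $q$,
\begin{equation}\label{Beq}
\limsup_{j\to\infty}\Big|\frac{\log|H_q(X_j,M)|}{v_j}-\delta_{q,n}\,c_M\Big|\leqslant C_n\rk M .
\end{equation}
More precisely, every cofinal tower has a subsequence, and numbers $\kappa_0,\dots,\kappa_{n-1}\geqslant0$ bounded in terms of $n$, such that along this subsequence, for every strongly acyclic $M$,
\begin{align}
\lim_j\frac{\log|H_q(X_j,M)|}{v_j}&=\lim_j\frac{\log|H_{2n-q}(X_j,M)|}{v_j}=\kappa_q\rk M\qquad(0\leqslant q<n),\label{B1}\\
\lim_j\frac{\log|H_n(X_j,M)|}{v_j}&=c_M+2\rk M\sum_{q<n}(-1)^{n-1-q}\kappa_q .\label{B2}
\end{align}
\end{theo}

The error in \eqref{Beq} is of lower order in the weight. Let $\lambda$ be a dominant weight with $\lambda_{n+1}\neq0$, and let $\lambda'$ be obtained by changing the sign of $\lambda_{n+1}$. For $p\geqslant1$, let $M_p$ be an arithmetic module all of whose summands have highest weight $p\lambda$ or $p\lambda'$. Such modules exist: take the tensor induction from $F$ to $\Q$ of a space of traceless tensors. The $L^2$-torsion is additive and takes the same value on $E_{p\lambda}$ and $E_{p\lambda'}$. Thus \cite[Theorem 1.1, Propositions 1.2 and 1.3]{MP13} gives
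\begin{equation}\label{weight}
c_{M_p}=\big(w_\lambda\,p+O(1)\big)\rk M_p,\qquad w_\lambda>0 .
\end{equation}
Up to normalization, $w_\lambda$ is the leading coefficient $W_0$ of \cite{BMZ,Ma}. Combining \eqref{Beq} and \eqref{weight} gives the next statement.

\begin{coro}\label{Cw}
Along every cofinal tower, for every $q$, as $p\to\infty$,
\begin{equation}
\limsup_{j\to\infty}\Big|\frac{\log|H_q(X_j,M_p)|}{p\,\rk M_p\; v_j}-\delta_{q,n}\,w_\lambda\Big|=O(p^{-1}).
\end{equation}
In particular, for large $p$ the group $H_n(X_j,M_p)$ grows exponentially, at the rate predicted by \eqref{conj} up to a factor $1+O(p^{-1})$.
\end{coro}

So the leading coefficient of the asymptotic torsion is the growth rate of a single homology group. Since the $\kappa_q$ do not depend on $M$, formula \eqref{B2} gives the same interpretation to every nonconstant term in the expansion of $c_{M_p}/\rk M_p$.

For a fixed $M$, the conjecture is reduced to a question about one prime at a time.

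\begin{coro}\label{D}
Let $M$ be strongly acyclic and let $(\n_j)$ be any tower. Then \eqref{conj} holds in all degrees if and only if
\begin{equation}\label{D1}
\dim_{\F_\ell}H_q(X_j,M/\ell M)=o(v_j)\quad\text{for every prime $\ell$ and every $q\notin\{n,n+1\}$}.
\end{equation}
If the tower is cofinal, this is equivalent to
\begin{equation}\label{D2}
\dim_{\F_\ell}H_q(X_j,\F_\ell)=o(v_j)\quad\text{for every prime $\ell$ and every $q<n$}.
\end{equation}
\end{coro}

We do not prove \eqref{D2}, so we do not obtain \eqref{conj} itself. We also prove nothing about trivial coefficients, or about large weights at a fixed level.

\subsection{Main techniques}

The proof of Theorem \ref{A} uses no analytic torsion. It has three steps.

\subsubsection{Sparse families of walls}
We cut $X_\n$ into polyhedra along closed totally geodesic hypersurfaces, which we call walls. We keep each wall with a small probability $\delta$. In degree $q\leqslant\iota(M)-2$ the homology of the union $W$ of the retained walls is finite, and so its order is $e^{O(\delta v_\n)}$. It remains to show that $H_q(W,M)$ accounts for almost all of $N\cdot H_q(X_\n,M)$. This cannot be done by a local deformation, because $W$ is too sparse to cut $X_\n$ into cells.

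\subsubsection{Finite differences}
We regard the relative chain complex of $(X_\n,W)$ as a function of the set of retained walls, and take its finite differences of order $m+1$. The key estimate, Theorem \ref{diff}, holds for any diagram of complexes with finite homology. It bounds the part of these differences that survives a little further sampling, summed over \emph{all} tuples of walls, by a multiple of the logarithmic size of the homology. A tuple of $m+1$ independent walls determines a cell of $X_\n$ up to bounded ambiguity. Hence at most cells the surviving group has bounded order.

\subsubsection{Gluing}
These differences carry the obstructions to pushing a chain into $W$ one cell at a time. After multiplication by a fixed integer, the obstructions vanish outside a small set of cells, and removing that set changes the homology very little.

Several ingredients are borrowed. The determinant bound is Gabber's lemma \cite{So}. Filling families of walls appear in Bergeron--Haglund--Wise \cite{BHW}, and their embedding in congruence covers goes back to Millson \cite{Mi}. Inductions over walls are used for $L^2$ and mod $\ell$ Betti numbers by Davis--Okun \cite{DO} and Avramidi--Okun--Schreve \cite{AOS}. Sparse random constructions are used to bound torsion in \cite{Sl}. Our finite differences are a form of the cross-effects of Eilenberg--Mac Lane \cite{EM}. Adding walls in successive rounds is the sprinkling device of percolation theory, and the gluing follows the method of acyclic carriers.

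\subsection{The organization of the paper}

Section \ref{s1} contains the determinant bound and the rational vanishing statements. Section \ref{s2} proves the estimate on finite differences and is independent of the geometry. The walls are constructed in Section \ref{s3}. Theorem \ref{A} is proved in Section \ref{s4}, and Theorem \ref{B} and Corollary \ref{D} in Section \ref{s5}.

Throughout, $|A|$ is the cardinality of $A$. The letter $C$ denotes a constant that may change from line to line. It may depend on $\Gamma$, $M$ and the cell structure, but not on $\n$ or on the parameter $\delta$.

\section{Twisted homology of subcomplexes}\label{s1}

This section collects two facts about homology with coefficients in $M$. In \S\ref{s1a} we bound torsion by the number of cells. In \S\ref{s1b} we show that unions of totally geodesic hypersurfaces have finite homology in low degrees.

\subsection{The determinant bound}\label{s1a}

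Consider a locally finite $\Gamma$-invariant decomposition of $\HH^m$ into compact convex polyhedra. It induces a cell structure on each $X_\n$, with at most $Cv_\n$ cells. Choose a basis of $M$ over each cell of $X$ and pull these bases back to $X_\n$. The columns of the boundary matrices of $C_\bullet(X_\n,M)$ then have Euclidean norm bounded independently of $\n$.

\begin{lemma}[Gabber]\label{gab}
If an integer matrix has $k$ rows, and its columns have norm at most $L\geqslant1$, then the torsion subgroup of its cokernel has order at most $L^k$. Consequently, for subcomplexes $A'\subset A\subset X_\n$,
\begin{equation}\label{gabeq}
\log|H_a(A,A';M)_\tors|\leqslant C\,\big|\{\text{$a$-cells of $A$ not in $A'$}\}\big| .
\end{equation}
\end{lemma}

\begin{proof}
If the matrix has rank $r$, the order in question is the greatest common divisor of its minors of size $r$. Each minor has absolute value at most $L^r$ by Hadamard's inequality. For \eqref{gabeq}, apply this to the relative boundary map from degree $a+1$ to degree $a$.
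\end{proof}

\begin{coro}\label{index}
Assume that $H_q(X_\n,M)$ is finite, and that a subcomplex $A$ contains all but $b$ of the $q$-cells. Then the image of $H_q(A,M)$ in $H_q(X_\n,M)$ has index at most $e^{Cb}$.
\end{coro}

\begin{proof}
The cokernel is finite and embeds in $H_q(X_\n,A;M)$, hence in its torsion subgroup.
\end{proof}

\subsection{Rational vanishing}\label{s1b}

We use the following standard case of the Vogan--Zuckerman vanishing theorem.

\begin{theo}[\cite{VZ}, {\cite[Chapters VI, VII]{BW}}]\label{vz}
Let $k\geqslant2$, let $\Gamma'$ be a torsion-free cocompact lattice in $\SO_0(k,1)$, and let $E'$ be a finite-dimensional unitary representation of $\Gamma'$. Then $H^a(\Gamma',E_\mu\otimes E')=0$ for $a<\iota(\mu)$.
\end{theo}

We recall how this form follows. By Matsushima's formula, a nonzero class comes from an irreducible unitary representation with $(\mathfrak g,K)$-cohomology in degree $a$. By \cite[Theorems 5.5 and 5.6]{VZ}, it is attached to a $\theta$-stable parabolic subalgebra. The Levi subgroup is the product of a compact group and $\SO_0(k-2r,1)$ for some $r$. The cohomology begins in degree $r$, and the highest weight vanishes on the last factor. So $\iota(\mu)\leqslant r\leqslant a$.

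By duality the same vanishing holds for homology.

\begin{prop}\label{van}
Let $Z\subset X_\n$ be a closed connected embedded totally geodesic submanifold of codimension $c\geqslant0$.
\begin{enumerate}
\item $H_a(Z,M_\C)=0$ for $a<\iota(M)-c$.
\item If $W$ is a finite union of closed connected embedded totally geodesic hypersurfaces of $Z$, then $H_a(W,M_\C)=0$ for $a<\iota(M)-c-1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume $c<\iota(M)\leqslant(m+1)/2$, so that $k=m-c\geqslant2$. By transfer, we may replace $\pi_1(Z)$ by a subgroup $\Gamma'$ of finite index contained in $\SO_0(k,1)\times\SO(c)$. It projects isomorphically onto a cocompact lattice in $\SO_0(k,1)$.

When $E_\lambda$ is restricted to the next smaller orthogonal group, the interlacing rule gives $|\mu_i|\geqslant|\lambda_{i+1}|$ for every summand $E_\mu$. Hence $\iota(\mu)\geqslant\iota(\lambda)-1$. Apply this $c$ times. Since $\SO(c)$ and the groups at the other real places are compact, $M_\C|_{\Gamma'}$ is a sum of modules $E_\mu\otimes E'$ with $E'$ unitary and $\iota(\mu)\geqslant\iota(M)-c$. Theorem \ref{vz} applies.

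(2) We use descending induction on $c$, the claim being empty for $c\geqslant\iota(M)-1$. For fixed $c$ we use induction on the number of hypersurfaces. Write $W=W'\cup Y$, where $W'$ is the union of the hypersurfaces other than $Y$. Distinct hypersurfaces meet transversally, so $W'\cap Y$ is a finite union of closed connected embedded totally geodesic hypersurfaces of $Y$. Consider the exact sequence
\[
H_a(W',M_\C)\oplus H_a(Y,M_\C)\longrightarrow H_a(W,M_\C)\longrightarrow H_{a-1}(W'\cap Y,M_\C).
\]
For $a<\iota(M)-c-1$, the outer terms vanish by (1) and the two induction hypotheses.
\end{proof}

\section{Finite differences along a random chain of subsets}\label{s2}

This section is purely algebraic. We define finite differences of diagrams in \S\ref{s2a} and a way to measure them in \S\ref{s2b}. The main estimate is proved in \S\ref{s2c}.

\subsection{Diagrams and their differences}\label{s2a}

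Let $\cY$ be a finite set. A \emph{diagram} is a functor on the set of subsets of $\cY$, ordered by inclusion. We use diagrams $P$ of finite abelian groups, and diagrams $K$ of bounded chain complexes of abelian groups with finite homology. We write $HK=\bigoplus_aH_aK$. For $A\subset\cY$, put $P^A(S)=P(S\cup A)$, and define $K^A$ in the same way.

The fibre of a chain map $f\colon B\to B'$ is the complex
\[
\Fib(f)_a=B_a\oplus B'_{a+1},\qquad \partial(x,y)=(\partial x,f(x)-\partial y).
\]
For $A\subset\cY$, define a new diagram by
\begin{equation}
\Delta_AK(S)=\Fib\big(K(S)\to K(S\cup A)\big).
\end{equation}
The operations $\Delta_A$ commute up to natural isomorphism. We write $\Delta_Y$ for $\Delta_{\{Y\}}$. For $T=(Y_1,\dots,Y_r)\in\cY^r$, we write $\Delta_T=\Delta_{Y_1}\cdots\Delta_{Y_r}$.

Let $\ker_YP$ and $\coker_YP$ be the kernel and the cokernel of $P\to P^{\{Y\}}$. The long exact sequence of a fibre gives an exact sequence of diagrams
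\begin{equation}\label{ex1}
0\to\coker_YHK\to H\Delta_YK\to\ker_YHK\to0 .
\end{equation}
The usual sequence for the fibres of a composition gives a sequence of diagrams, exact in the middle,
\begin{equation}\label{ex2}
H\Delta_AK\to H\Delta_{A\cup\{Y\}}K\to H(\Delta_YK)^A .
\end{equation}

\subsection{The surviving part of a diagram}\label{s2b}

Let $(\tau_Y)_{Y\in\cY}$ be independent random variables, uniform on $[0,1]$, and put $S_t=\{Y:\tau_Y\leqslant t\}$. For an interval $I=[s,t]\subset[0,1]$, set
\begin{equation}
\|P\|_I=\E\,\log\big|\im\big(P(S_s)\to P(S_t)\big)\big|,\qquad \|K\|_I=\|HK\|_I .
\end{equation}
Enlarging $I$ can only decrease these numbers.

\begin{lemma}\label{basic}
Let $0\leqslant s<t<u\leqslant1$.
\begin{enumerate}
\item If $P'\to P\to P''$ is exact in the middle, then $\|P\|_{[s,u]}\leqslant\|P''\|_{[s,t]}+\|P'\|_{[t,u]}$.
\item If $s>0$, then $\|P^A\|_{[s,t]}\leqslant s^{-|A|}\|P\|_{[s,t]}$.
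\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G$ be the image of $P(S_s)$ in $P(S_t)$, and let $G'$ be the kernel of $G\to P''(S_t)$. Then $G/G'$ embeds in the image of $P''(S_s)\to P''(S_t)$. The group $G'$ comes from $P'(S_t)$. So its image in $P(S_u)$ has order at most that of the image of $P'(S_t)\to P'(S_u)$.

(2) The event $A\subset S_s$ has probability $s^{|A|}$. Conditionally on it, the pair $(S_s,S_t)$ has the unconditional law of $(S_s\cup A,S_t\cup A)$.
\end{proof}

\begin{lemma}\label{one}
For $0\leqslant s<t<u\leqslant1$,
\begin{equation}
\sum_{Y\in\cY}\|\ker_YP\|_{[s,u]}\leqslant\frac{\|P\|_{[s,t]}}{u-t},\qquad
\sum_{Y\in\cY}\|\coker_YP\|_{[s,u]}\leqslant\frac{\|P\|_{[t,u]}}{t-s}.
\end{equation}
\end{lemma}

\begin{proof}
Almost surely the labels $\tau_Y$ are distinct. Let $k_Y$ and $c_Y$ be the logarithms of the orders of the images of
\begin{align*}
\ker_YP(S_s\setminus\{Y\})&\to\ker_YP(S_u\setminus\{Y\}),\\
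\coker_YP(S_s\setminus\{Y\})&\to\coker_YP(S_u\setminus\{Y\}).
\end{align*}
Both are independent of $\tau_Y$. The diagrams $\ker_YP$ and $\coker_YP$ vanish on sets containing $Y$. Hence
\[
\|\ker_YP\|_{[s,u]}\leqslant\E k_Y,\qquad\|\coker_YP\|_{[s,u]}\leqslant\E c_Y .
\]

For $x\in[t,u]$, let $G_x$ be the image of $P(S_s)$ in $P(S_x)$. Its order is nonincreasing in $x$. Suppose $t<\tau_Y\leqslant u$, and put $S^-=S_{\tau_Y}\setminus\{Y\}$, so that $S_s\subset S^-\subset S_u\setminus\{Y\}$. The image of $\ker_YP(S_s)$ in $P(S^-)$ has order at least $e^{k_Y}$, and it maps to zero in $P(S_{\tau_Y})$. So $\log|G_x|$ drops by at least $k_Y$ at $x=\tau_Y$. Therefore
\[
\log|G_t|\geqslant\sum_Y\mathbf 1_{\{t<\tau_Y\leqslant u\}}\,k_Y .
\]
Taking expectations gives the first inequality.

For $x\in[s,t]$, let $J_x$ be the image of $P(S_x)$ in $P(S_u)$. These subgroups increase with $x$. Suppose $s<\tau_Y\leqslant t$, and let $B$ be the image of $P(S_u\setminus\{Y\})$ in $P(S_u)$. Then $J_x\subset B$ for $x<\tau_Y$. On the other hand, $J_{\tau_Y}$ contains the image of $P(S_s\cup\{Y\})$, whose image in $P(S_u)/B$ has order $e^{c_Y}$. So $\log|J_x|$ rises by at least $c_Y$ at $x=\tau_Y$. Therefore
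\[
\log|J_t|\geqslant\sum_Y\mathbf 1_{\{s<\tau_Y\leqslant t\}}\,c_Y .
\]
Taking expectations gives the second inequality.
\end{proof}

\subsection{Differences of higher order}\label{s2c}

The essential feature of the next bound is that it does not involve $|\cY|$.

\begin{theo}\label{diff}
Assume that $\log|HK(S)|\leqslant D$ for all $S\subset\cY$. Then for every $r\geqslant0$ and every interval $I\subset[0,1]$ of length $\theta>0$,
\begin{equation}
\sum_{T\in\cY^r}\|\Delta_TK\|_I\leqslant2^{r(r+2)}\,\theta^{-r}D .
\end{equation}
\end{theo}

\begin{proof}
The case $r=0$ is clear. Cut $I$ into four consecutive intervals $I_1,\dots,I_4$ of equal length. For any diagram of complexes $K'$, the sequence \eqref{ex1} and Lemma \ref{basic}(1) give
\[
\|\Delta_YK'\|_I\leqslant\|\ker_YHK'\|_{I_1\cup I_2}+\|\coker_YHK'\|_{I_3\cup I_4}.
\]
By Lemma \ref{one},
\[
\sum_Y\|\Delta_YK'\|_I\leqslant\frac4\theta\big(\|K'\|_{I_1}+\|K'\|_{I_4}\big).
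\]
Take $K'=\Delta_{T'}K$ and sum over $T'\in\cY^{r-1}$. By induction, the total is at most
\[
\frac8\theta\,2^{(r-1)(r+1)}\Big(\frac4\theta\Big)^{r-1}D=2^{r(r+2)}\theta^{-r}D.\qedhere
\]
\end{proof}

We shall need differences with respect to small subsets of $\cY$.

\begin{coro}\label{group}
Let $K$ and $D$ be as in Theorem \ref{diff}. For each $\sigma$ in a finite set, let $\omega_1(\sigma),\dots,\omega_r(\sigma)$ be nonempty subsets of $\cY$ with at most $w$ elements each. Assume that each $T\in\cY^r$ lies in $\omega_1(\sigma)\times\dots\times\omega_r(\sigma)$ for at most $\nu$ indices $\sigma$. Then for $I=[s,t]$ with $0<s<t\leqslant1$,
\begin{equation}
\sum_\sigma\big\|\Delta_{\omega_1(\sigma)}\cdots\Delta_{\omega_r(\sigma)}K\big\|_I\leqslant c(r,w,I)\,\nu D,
\end{equation}
where $c(r,w,I)$ depends only on $r$, $w$ and $I$.
\end{coro}

\begin{proof}
Let $A=\{Y_1,\dots,Y_k\}$ with $k\leqslant w$, and put $A_l=\{Y_1,\dots,Y_{l-1}\}$. Cut $I$ into $w$ equal intervals, and name the first $k$ of them $J_k,\dots,J_1$ from left to right. Applying \eqref{ex2} and Lemma \ref{basic}(1) repeatedly, and then Lemma \ref{basic}(2), we get for any $K'$
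\[
\|\Delta_AK'\|_I\leqslant\sum_{l=1}^k\big\|(\Delta_{Y_l}K')^{A_l}\big\|_{J_l}\leqslant s^{-w}\sum_{Y\in A}\sum_J\|\Delta_YK'\|_J,
\]
where $J$ runs over the $w$ subintervals. Since the differences commute, we can apply this to each of the $r$ factors in turn. This gives
\[
\big\|\Delta_{\omega_1(\sigma)}\cdots\Delta_{\omega_r(\sigma)}K\big\|_I\leqslant s^{-rw}\sum_{T\in\prod_i\omega_i(\sigma)}\ \sum_J\|\Delta_TK\|_J,
\]
where $J$ now runs over $w^r$ equal subintervals of $I$. Sum over $\sigma$ and apply Theorem \ref{diff} on each $J$.
\end{proof}

\section{Walls in congruence covers}\label{s3}

Here we build the geometric data to which Corollary \ref{group} will be applied. In \S\ref{s3a} we choose the hyperplanes. In \S\ref{s3b} we attach sets of walls to each cell and check the multiplicity condition. In \S\ref{s3c} we associate a subcomplex with every set of walls. From now on,
\[
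r=m+1 .
\]

\subsection{A generic arrangement}\label{s3a}

View $\HH^m$ as a sheet of the hyperboloid in $V_{\mathbb R}$. For a spacelike vector $u$, put $\Pi_u=u^\perp\cap\HH^m$. If $u\in\Lambda$, the family $(\Pi_{\gamma u})_{\gamma\in\Gamma}$ of hyperplanes is locally finite. Indeed, the vectors $\gamma u$ whose hyperplanes meet a given compact set lie in $\Lambda$ and are bounded at every real place.

Choose a closed ball $B\subset\HH^m$ whose $\Gamma$-translates cover $\HH^m$. Choose a compact convex polytope containing $B$ in its interior. Let $k$ be its number of facets and let $R$ be larger than its diameter. The set
\[
\Phi=\{\gamma\in\Gamma:d(B,\gamma B)\leqslant R\}
\]
is finite.

\begin{lemma}\label{generic}
There are spacelike vectors $u_{i,a}\in\Lambda$, for $1\leqslant i\leqslant r$ and $1\leqslant a\leqslant k$, with the following properties.
\begin{enumerate}
\item Each $\langle\cdot,u_{i,a}\rangle$ is negative on $B$. The polytope
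\[
P_i=\{x\in\HH^m:\langle x,u_{i,a}\rangle\leqslant0\text{ for all }a\}
\]
is compact, of diameter less than $R$.
\item For all $\gamma_1,\dots,\gamma_r\in\Phi$ and all $a_1,\dots,a_r$, the vectors $\gamma_iu_{i,a_i}$ form a basis of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (1) holds on a neighbourhood in $V_{\mathbb R}^{rk}$ of $r$ copies of the normal vectors of the chosen polytope. Condition (2) says that finitely many nonzero polynomials do not vanish. Since $V$ is dense in $V_{\mathbb R}$, both can be met in $V^{rk}$. We then clear denominators.
\end{proof}

Let $\mathcal H$ be the set of all hyperplanes $\Pi_{\gamma u_{i,a}}$, $\gamma\in\Gamma$. It decomposes $\HH^m$ into closed convex cells. A cell lies on one side of each hyperplane of $\mathcal H$. Hence
\begin{equation}\label{inside}
\text{a cell which meets $\gamma B$ is contained in $\gamma P_i$ for every $i$.}
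\end{equation}
In particular, all cells are compact, of diameter less than $R$. This is the cell structure to which we apply \S\ref{s1a}.

\begin{lemma}\label{embed}
For all but finitely many $\n$, every closed cell embeds in $X_\n$, and the image of every hyperplane of $\mathcal H$ is a closed embedded hypersurface.
\end{lemma}

\begin{proof}
Only finitely many conjugacy classes of $\Gamma$ move some point by at most $R$. A nontrivial class meets $\Gamma_\n$ for only finitely many $\n$. This gives the first claim.

Let $u=\gamma u_{i,a}$ and $g\in\Gamma_\n$, and suppose that $\Pi_{gu}$ meets $\Pi_u$. Then at each real place $u$ and $gu$ lie in a common positive definite subspace. By the Cauchy--Schwarz inequality, the element
\[
\beta=\langle u,u\rangle-\langle gu,u\rangle\in\n
\]
has all its conjugates bounded independently of $\gamma$, $g$ and $\n$. So $\beta=0$ for all but finitely many $\n$. Then $\langle gu-u,gu-u\rangle=2\beta=0$, and $gu=u$ because $V$ is anisotropic. Thus the image of $\Pi_u$ is embedded. It is closed by local finiteness.
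\end{proof}

For the rest of this section $\n$ is as in Lemma \ref{embed}. The images in $X_\n$ of the hyperplanes of $\mathcal H$ are the \emph{walls}. Let $\cY$ be the set of walls.

\subsection{The walls attached to a cell}\label{s3b}

Let $\sigma$ be a closed cell of $X_\n$, with a lift $\widetilde\sigma$. Let $\omega_i(\sigma)\subset\cY$ be the set of images of the hyperplanes
\begin{equation}
\Pi_{\gamma u_{i,a}},\qquad \gamma B\cap\widetilde\sigma\neq\emptyset,\quad1\leqslant a\leqslant k .
\end{equation}
This set does not depend on the lift. It is nonempty and has at most $w=k|\Phi|$ elements. If $\sigma'$ is a face of $\sigma$, then $\omega_i(\sigma')\subset\omega_i(\sigma)$.

The next lemma is where we use that $\Gamma_\n$ is a principal congruence subgroup.

\begin{lemma}\label{mult}
There is $\nu$, independent of $\n$, such that every $T\in\cY^r$ lies in $\omega_1(\sigma)\times\dots\times\omega_r(\sigma)$ for at most $\nu$ cells $\sigma$.
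\end{lemma}

\begin{proof}
Each cell $\sigma$ is the image of $\gamma\sigma_0$, where $\gamma\in\Gamma$ and $\sigma_0$ is one of the finitely many cells meeting $B$. An element of $\prod_i\omega_i(\sigma)$ is then the tuple of images of the $\Pi_{\gamma e_i}$, where $e_i=\gamma_iu_{i,a_i}$ and $\gamma_i\in\Phi$. By Lemma \ref{generic}(2), $(e_i)$ is one of finitely many bases of $V$ contained in $\Lambda$. So we may fix $\sigma_0$ and $(e_i)$, and bound the number of cosets $\Gamma_\n\gamma$ giving the tuple $T$.

If $\gamma$ and $\gamma'$ both give $T$, then $\gamma'e_i=\pm g_i\gamma e_i$ for some $g_i\in\Gamma_\n$. Hence $\gamma'e_i\equiv\pm\gamma e_i$ modulo $\n\Lambda$. The coset of $\gamma'$ is determined by the map $\Lambda\to\Lambda/\n\Lambda$ that it induces. Once the $r$ signs are chosen, this map is known on $\Lambda_0=\sum_i\cO e_i$. So the number of cosets is at most
\[
2^r\,\big|\Hom_\Z(\Lambda/\Lambda_0,\Lambda/\n\Lambda)\big|\leqslant2^r\,[\Lambda:\Lambda_0]^{\rk_\Z\Lambda}.\qedhere
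\]
\end{proof}

\subsection{Unions of walls}\label{s3c}

For $S\subset\cY$, let $W(S)$ be the union of the walls in $S$. Let $U(S)$ be the union of $W(S)$ and of the images of those polytopes $\gamma P_i$ for which all $k$ hyperplanes $\Pi_{\gamma u_{i,a}}$ project to walls in $S$. Both are subcomplexes of $X_\n$ and increase with $S$. By \eqref{inside},
\begin{equation}\label{contain}
\sigma\subset U(S)\quad\text{whenever }\omega_i(\sigma)\subset S\text{ for some }i .
\end{equation}

\begin{lemma}\label{union}
For $a\leqslant\iota(M)-2$, the group $H_a(W(S),M)$ is finite and maps isomorphically onto $H_a(U(S),M)$.
\end{lemma}

\begin{proof}
Finiteness is Proposition \ref{van}(2) with $Z=X_\n$. Let $\widetilde W$ be the preimage of $W(S)$ in $\HH^m$. Each added polytope has its boundary in $\widetilde W$. So the preimage of $U(S)$ is the union of $\widetilde W$ and some bounded components of its complement. These components are open convex polytopes, and the torsion-free group $\Gamma_\n$ permutes them freely. Hence $U(S)$ is obtained from $W(S)$ by attaching cells of dimension $m$. This does not change homology in degrees at most $m-2$, and $\iota(M)\leqslant m$.
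\end{proof}

\section{The homology outside the middle degree}\label{s4}

We now prove Theorem \ref{A}. In \S\ref{s4a} we attach a complex to each cell. In \S\ref{s4b} we glue local primitives in these complexes. In \S\ref{s4c} we choose the walls at random and conclude, and \S\ref{s4d} treats the upper degrees. Until \S\ref{s4d}, we fix $0\leqslant q\leqslant\iota(M)-2$ and an ideal $\n$ as in Lemma \ref{embed}. All chains and homology groups have coefficients in $M$.

\subsection{The local complexes}\label{s4a}

For $S\subset\cY$, let $K(S)$ be the following quotient of the cellular chain complex of the pair $(X_\n,U(S))$:
\begin{equation}
K(S)_a=\begin{cases}
C_a(X_\n,U(S))&\text{if }a<q,\\
C_q(X_\n,U(S))\big/\partial C_{q+1}(X_\n,U(S))&\text{if }a=q,\\
0&\text{if }a>q.
\end{cases}
\end{equation}
This is a diagram. Its homology is $H_a(X_\n,U(S))$ for $a\leqslant q$, and zero for $a>q$. For $a\leqslant q$, the groups $H_a(X_\n)$ and $H_{a-1}(U(S))$ are finite by Proposition \ref{van}(1) and Lemma \ref{union}. So $HK(S)$ is finite, and \eqref{gabeq} gives
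\begin{equation}\label{size}
\log|HK(S)|\leqslant Cv_\n\qquad\text{for all }S\subset\cY .
\end{equation}

For a cell $\sigma$, set
\begin{equation}
D_\sigma=\Delta_{\omega_1(\sigma)}\cdots\Delta_{\omega_r(\sigma)}K .
\end{equation}
Explicitly,
\begin{equation}\label{cube}
D_\sigma(S)_a=\bigoplus_{E\subset\{1,\dots,r\}}K\Big(S\cup\bigcup_{i\in E}\omega_i(\sigma)\Big)_{a+|E|}.
\end{equation}
The complex $D_\sigma(S)$ is functorial for inclusions of sets $S$ and for inclusions of faces $\sigma$. We have two chain maps
\begin{equation}
C_\bullet(\sigma)\xrightarrow{\ \alpha\ }D_\sigma(S)\xrightarrow{\ \pi\ }K(S),
\end{equation}
where $C_\bullet(\sigma)$ is the chain complex of the closed cell. The map $\pi$ is the projection onto the summand $E=\emptyset$ of \eqref{cube}. The map $\alpha$ is the natural map $C_\bullet(\sigma)\to K(S)$, placed in that summand. It is a chain map because, by \eqref{contain}, the natural map to $K(S\cup\omega_i(\sigma))$ is zero for every $i$. Both $\alpha$ and $\pi$ are natural in $S$ and $\sigma$.

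\subsection{Gluing local primitives}\label{s4b}

\begin{prop}\label{glue}
Let $S^0\subset\dots\subset S^{q+1}\subset\cY$ and let $N_0\geqslant1$. Let $A\subset X_\n$ be a subcomplex of dimension at most $q$. Assume that for every cell $\sigma$ of $A$ and every $0\leqslant a\leqslant q$, the integer $N_0$ annihilates the image of
\[
HD_\sigma(S^a)\to HD_\sigma(S^{a+1}).
\]
Then $N_0^{q+1}$ annihilates the image of $H_q(A)\to H_q(X_\n,U(S^{q+1}))$.
\end{prop}

\begin{proof}
For an $a$-cell $\sigma$ of $A$, let $M_\sigma\cong M$ be the corresponding summand of $C_a(A)$. By induction on $a$ we construct homomorphisms
\[
h_\sigma\colon M_\sigma\to D_\sigma(S^{a+1})_{a+1}.
\]
If $x$ is an $a$-chain supported in a closed cell $\sigma'$ of $A$, we write $h(x)\in D_{\sigma'}(S^{a+1})_{a+1}$ for the sum of the images of the $h_\sigma(x_\sigma)$, where the $x_\sigma$ are the components of $x$. We put $h=0$ in degree $-1$. We require, for $x\in M_\sigma$,
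\begin{equation}\label{homotopy}
\partial h(x)=N_0^{a+1}\alpha(x)-N_0\,h(\partial x)\qquad\text{in }D_\sigma(S^{a+1}).
\end{equation}
By linearity and naturality, the same identity then holds for every $a$-chain supported in a closed cell.

Assume that $h$ has been constructed in dimensions less than $a$. For $x\in M_\sigma$, put
\[
z=N_0^a\,\alpha(x)-h(\partial x)\in D_\sigma(S^a)_a .
\]
Identity \eqref{homotopy} in degree $a-1$ gives $\partial h(\partial x)=N_0^a\alpha(\partial x)$. So $z$ is a cycle. By hypothesis, $N_0z$ becomes a boundary in $D_\sigma(S^{a+1})$. Since $M_\sigma$ is free, we can choose a primitive $h_\sigma(x)$ depending linearly on $x$. This gives \eqref{homotopy}.

Now compose each $h_\sigma$ with $\pi$ and with the map to $K(S^{q+1})$. We obtain homomorphisms $\bar h\colon C_a(A)\to K(S^{q+1})_{a+1}$ such that
\[
\partial\bar h(x)=N_0^{a+1}\bar x-N_0\,\bar h(\partial x),
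\]
where $\bar x$ is the image of $x$ in $K(S^{q+1})$. If $x$ is a $q$-cycle, then $N_0^{q+1}\bar x$ is a boundary, as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{A} for $q\leqslant\iota(M)-2$}\label{s4c}

Fix $0<\delta<1/2$. Give the walls independent uniform labels as in \S\ref{s2b}, and put
\[
t_a=\delta+\frac{a\delta}{q+1},\qquad S^a=S_{t_a}\qquad(0\leqslant a\leqslant q+1).
\]
For a cell $\sigma$, define
\[
\rho(\sigma)=\sum_{a=0}^q\log\big|\im\big(HD_\sigma(S^a)\to HD_\sigma(S^{a+1})\big)\big| .
\]
We apply Corollary \ref{group} on each interval $[t_a,t_{a+1}]$, using Lemma \ref{mult} and \eqref{size}. It gives a constant $C_\delta>0$, independent of $\n$, such that
\begin{equation}\label{e1}
\E\sum_\sigma\rho(\sigma)\leqslant C_\delta\,v_\n .
\end{equation}
Each wall belongs to $S^{q+1}$ with probability $2\delta$, and each cell lies on a bounded number of walls. Hence
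\begin{equation}\label{e2}
\E\,\big|\{\text{cells of }W(S^{q+1})\}\big|\leqslant C\delta\,v_\n .
\end{equation}
By Markov's inequality, there is a choice of labels for which both random variables are at most three times these bounds. We fix such a choice.

Put $L=3C_\delta/\delta$, and call a cell \emph{bad} if $\rho(\sigma)>L$. There are at most $\delta v_\n$ bad cells. Let $A$ be the subcomplex formed by the cells of dimension at most $q$ which are not bad and have no bad face. A cell is a face of a bounded number of cells, so $A$ contains all but $C\delta v_\n$ of the $q$-cells.

Set $N_0=\lceil e^L\rceil!$ and $N=N_0^{q+1}$. These integers do not depend on $\n$. Since $N_0$ annihilates every group of order at most $e^L$, Proposition \ref{glue} applies to $A$.

Let $G=H_q(X_\n)$, and let $G'\subset G$ be the image of $H_q(A)$. By Corollary \ref{index},
\begin{equation}\label{f1}
\log[G:G']\leqslant C\delta\,v_\n .
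\end{equation}
By Proposition \ref{glue}, the subgroup $NG'$ maps to zero in $H_q(X_\n,U(S^{q+1}))$. So it lies in the image of $H_q(U(S^{q+1}))$. By Lemma \ref{union}, the latter group is finite and isomorphic to $H_q(W(S^{q+1}))$. Therefore \eqref{gabeq} and our choice of labels give
\begin{equation}\label{f2}
\log|NG'|\leqslant\log\big|H_q(W(S^{q+1}))\big|\leqslant C\delta\,v_\n .
\end{equation}
Since $|NG|\leqslant[G:G']\,|NG'|$, we obtain $\log|NG|\leqslant C\delta v_\n$, where $C$ does not depend on $\delta$ or $\n$. Choose $\delta$ with $C\delta\leqslant\varepsilon$. Finally, multiply $N$ by the orders of the finite groups $H_q(X_\n)$ for the finitely many ideals excluded in Lemma \ref{embed}. This proves \eqref{Aeq}.\qed

\subsection{The upper degrees}\label{s4d}

Let $m=2n+1$ and let $M$ be strongly acyclic. The dual lattice $M^\vee$ is strongly acyclic too. By Proposition \ref{van}(1) and Poincar\'e duality, both modules have finite homology in all degrees. Poincar\'e duality and the universal coefficient theorem then give
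\begin{equation}\label{dual}
H_q(X_\n,M)\cong H^{m-q}(X_\n,M)\cong\Hom\big(H_{2n-q}(X_\n,M^\vee),\Q/\Z\big).
\end{equation}
In particular $H_m(X_\n,M)=0$. We have proved \eqref{Aeq} for $q\leqslant n-1$, for $M$ and for $M^\vee$. By \eqref{dual} it holds for $q\geqslant n+1$. This completes the proof of Theorem \ref{A}.\qed

\begin{remark}
The argument stops at $q=n$ because a wall has dimension $2n$ and nonzero Euler characteristic, so that its homology in degree $n$ is infinite. Then \eqref{f2} is no longer available.
\end{remark}

\section{The growth rate in each degree}\label{s5}

In this section $m=2n+1$ and $M$ is strongly acyclic. By Theorem \ref{A}, it remains to understand the quotients $H_q/NH_q$ for fixed $N$. In \S\ref{s5a} we show that in a cofinal tower they depend on $M$ only through its rank. Theorem \ref{B} is deduced in \S\ref{s5b}, and Corollary \ref{D} in \S\ref{s5c}.

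\subsection{The part of bounded exponent}\label{s5a}

For $N\geqslant1$, put
\begin{align*}
a_{q,j}(M,N)&=\log\big|H_q(X_j,M)\otimes\Z/N\big|,\\
a_{q,j}(N)&=\log\big|H_q(X_j,\Z)_\tors\otimes\Z/N\big| .
\end{align*}

\begin{lemma}\label{compare}
In a cofinal tower, for fixed $M$, $N$ and $q$,
\begin{equation}
a_{q,j}(M,N)=\rk M\cdot a_{q,j}(N)+o(v_j).
\end{equation}
\end{lemma}

\begin{proof}
In a basis of $M$, the matrix entries of $\gamma\in\Gamma$ are polynomials with rational coefficients in the matrix entries of $\gamma$ on $\Lambda$. So $\Gamma_{\n_j}$ acts trivially on $M/NM$ for large $j$. For such $j$,
\[
H_q(X_j,M/NM)\cong H_q(X_j,\Z/N)^{\rk M}.
\]
In a finite abelian group, the kernel and the cokernel of multiplication by $N$ have the same order. Computing both sides by the universal coefficient theorem, we get
\[
a_{q,j}(M,N)+a_{q-1,j}(M,N)=\rk M\,\big(a_{q,j}(N)+a_{q-1,j}(N)+b_q(X_j)\log N\big),
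\]
where $b_q$ is the rational Betti number. The $L^2$-Betti numbers of a closed hyperbolic manifold of odd dimension vanish \cite{Do}. So $b_q(X_j)=o(v_j)$ by L\"uck's approximation theorem \cite{Lu}. The lemma follows by induction on $q$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{s5b}

The injectivity radius of $X_j$ tends to infinity. Once it exceeds $1$, cover $X_j$ by the balls of radius $1/4$ centred at a maximal $1/4$-separated set. The nerve of this cover is homotopy equivalent to $X_j$. Its vertex degrees are bounded in terms of $n$, and so is its number of vertices per unit volume. By Lemma \ref{gab}, there is $C_n'$, depending only on $n$, such that for all large $j$ and all $N$,
\begin{equation}\label{triv}
a_{q,j}(N)\leqslant\log|H_q(X_j,\Z)_\tors|\leqslant C_n'\,v_j .
\end{equation}
By a diagonal argument, we pass to a subsequence along which $a_{q,j}(N)/v_j$ converges for every $q$ and $N$. Let $\kappa_q(N)$ be the limit. It does not decrease when $N$ is replaced by a multiple. Set
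\begin{equation}
\kappa_q=\sup_N\kappa_q(N)\in[0,C_n'].
\end{equation}
Neither the subsequence nor $\kappa_q$ depends on $M$.

Let $q<n$ and $\varepsilon>0$. Choose $N$ such that \eqref{Aeq} holds and $\kappa_q(N)\geqslant\kappa_q-\varepsilon$. This is possible because both conditions persist for multiples of $N$. We have
\begin{equation}\label{split}
\log|H_q(X_j,M)|=a_{q,j}(M,N)+\log|N\cdot H_q(X_j,M)| .
\end{equation}
By Lemma \ref{compare}, every limit point of $\log|H_q(X_j,M)|/v_j$ lies between $(\kappa_q-\varepsilon)\rk M$ and $\kappa_q\rk M+\varepsilon$. So the limit is $\kappa_q\rk M$. Applying this to $M^\vee$ and using \eqref{dual}, we get \eqref{B1}. Substituting \eqref{B1} in \eqref{alt} gives \eqref{B2}.

Every subsequence of a cofinal tower is cofinal, so it has a further subsequence on which \eqref{B1} and \eqref{B2} hold. This proves \eqref{Beq} with $C_n=2nC_n'$.\qed

\subsection{Proof of Corollary \ref{D}}\label{s5c}

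Let $d_{q,j}(\ell)=\dim_{\F_\ell}H_q(X_j,M)\otimes\F_\ell$. The universal coefficient theorem gives
\[
\dim_{\F_\ell}H_q(X_j,M/\ell M)=d_{q,j}(\ell)+d_{q-1,j}(\ell).
\]
So \eqref{D1} says that $d_{q,j}(\ell)=o(v_j)$ for every $\ell$ and every $q\neq n$. This clearly follows from \eqref{conj}.

Conversely, assume it, and let $q\neq n$. For fixed $N=\prod\ell^{k_\ell}$,
\[
a_{q,j}(M,N)\leqslant\sum_\ell k_\ell\,d_{q,j}(\ell)\log\ell=o(v_j).
\]
By \eqref{split} and Theorem \ref{A}, $\log|H_q(X_j,M)|=o(v_j)$. The case $q=n$ of \eqref{conj} then follows from \eqref{alt}.

If the tower is cofinal, $M/\ell M$ is a trivial local system on $X_j$ for large $j$. Poincar\'e duality over $\F_\ell$ exchanges the degrees $q\leqslant n-1$ and $q\geqslant n+2$. Hence \eqref{D1} and \eqref{D2} are equivalent.\qed

\begin{remark}
Condition \eqref{D2} does not involve $M$. It also follows from \eqref{conj} for trivial coefficients, since $b_q(X_j)=o(v_j)$. Thus, in a cofinal tower, the conjecture for $\Z$, or for any one strongly acyclic module, implies the conjecture for all strongly acyclic modules.
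\end{remark}

\begin{thebibliography}{99}

\bibitem{ABFG} M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk and D.~Gaboriau, \emph{On homology torsion growth}, J. Eur. Math. Soc. \textbf{27} (2025), 2293--2357.

\bibitem{AGN} M.~Ab\'ert, T.~Gelander and N.~Nikolov, \emph{Rank, combinatorial cost, and homology torsion growth in higher rank lattices}, Duke Math. J. \textbf{166} (2017), 2925--2964.

\bibitem{AOS} G.~Avramidi, B.~Okun and K.~Schreve, \emph{Homology growth, hyperbolization, and virtual fibering}, Geom. Topol. \textbf{28} (2024).

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

\bibitem{BMZ} J.-M.~Bismut, X.~Ma and W.~Zhang, \emph{Asymptotic torsion and Toeplitz operators}, J. Inst. Math. Jussieu \textbf{16} (2017), 223--349.

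\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Math. Surveys Monogr. 67, Amer. Math. Soc., 2000.

\bibitem{Ch} J.~Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. (2) \textbf{109} (1979), 259--322.

\bibitem{DO} M.~W.~Davis and B.~Okun, \emph{Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups}, Geom. Topol. \textbf{5} (2001), 7--74.

\bibitem{Do} J.~Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. \textbf{77} (1979), 395--400.

\bibitem{EM} S.~Eilenberg and S.~Mac Lane, \emph{On the groups $H(\Pi,n)$, II}, Ann. of Math. (2) \textbf{60} (1954), 49--139.

\bibitem{Lu} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

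\bibitem{Ma} Q.~Ma, \emph{Toeplitz operators and the full asymptotic torsion forms}, arXiv preprint, January 2023.

\bibitem{MM} S.~Marshall and W.~M\"uller, \emph{On the torsion in the cohomology of arithmetic hyperbolic $3$-manifolds}, Duke Math. J. \textbf{162} (2013), 863--888.

\bibitem{Mi} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. (2) \textbf{104} (1976), 235--247.

\bibitem{Mu78} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem{Mu93} W.~M\"uller, \emph{Analytic torsion and $R$-torsion for unimodular representations}, J. Amer. Math. Soc. \textbf{6} (1993), 721--753.

\bibitem{Mu12} W.~M\"uller, \emph{The asymptotics of the Ray--Singer analytic torsion of hyperbolic $3$-manifolds}, in Metric and differential geometry, Progr. Math. 297, Birkh\"auser, 2012, 317--352.

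\bibitem{MP13} W.~M\"uller and J.~Pfaff, \emph{Analytic torsion and $L^2$-torsion of compact locally symmetric manifolds}, J. Differential Geom. \textbf{95} (2013), 71--119.

\bibitem{MP14} W.~M\"uller and J.~Pfaff, \emph{On the growth of torsion in the cohomology of arithmetic groups}, Math. Ann. \textbf{359} (2014), 537--555.

\bibitem{Sl} R.~Slutsky, \emph{Sparse random covers and growth of torsion in first homology}, arXiv:2608.05037.

\bibitem{So} C.~Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. \textbf{517} (1999), 209--221.

\bibitem{VZ} D.~A.~Vogan and G.~J.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

\end{thebibliography}

\end{document}
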